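\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bc}{\mathbf c}
\newcommand{\bG}{\mathbf G}
\newcommand{\tV}{\widetilde V}
\newcommand{\tdel}{\widetilde\delta{}^*}

\begin{document}

\title[Kerr--de~Sitter black holes and collisionless matter]{The non-linear stability of slowly rotating Kerr--de~Sitter black holes for the Einstein--Vlasov system}
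\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that slowly rotating Kerr--de~Sitter black holes are asymptotically stable as solutions of the Einstein--Vlasov system with cosmological constant $\Lambda>0$. The perturbations need not have any symmetry, and the matter, whose momentum support is compact, may populate the trapped set. For massless particles this holds for every subextremal black hole mass $M$. For massive particles it holds if $\Lambda M^2>4/5625$ and fails if $\Lambda M^2<4/5625$. Following Hintz and Vasy, we regard the final black hole parameters and a finite-dimensional modification of the gauge as unknowns; we determine them by a degree argument. The main new ingredient is an estimate, without loss of derivatives, for velocity averages of Vlasov fields near trapped orbits of a dynamical spacetime.
\end{abstract}

\maketitle
\tableofcontents

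\section{Introduction}

In general relativity, a cloud of particles of rest mass $m\geq0$ which never collide is modelled by the Einstein--Vlasov system. The unknowns are a metric $g$ of signature $(-,+,+,+)$ on a $4$-manifold and a density $f\geq0$ on the set of future directed momenta of mass $m$. They satisfy
\begin{equation}\label{EqEV}
  \Ric(g)-\Lambda g=T-\tfrac12(\tr_gT)g,\qquad f\text{ is constant along geodesics},
\end{equation}
where $T$ is the energy-momentum tensor of $f$. We take $\Lambda>0$. Among the solutions with $f=0$ are the Kerr--de~Sitter metrics $g_b$. They are labelled by a mass and an angular momentum vector, $b\in\R\times\R^3$.

Fix $b_0=(M,0)$ with $0<9\Lambda M^2<1$. Then $g_0:=g_{b_0}$ is a Schwarzschild--de~Sitter metric. Its event and cosmological horizons lie at the positive roots $r_-<r_+$ of
\[
  \mu(r)=1-\frac{2M}{r}-\frac{\Lambda r^2}{3}.
\]
As in \cite{HV}, we work on $\Omega=[0,\infty)_t\times Y$, where $Y=\{x\in\R^3\colon r_1\leq|x|\leq r_2\}$ is a shell reaching slightly past both horizons. Initial data for \eqref{EqEV} consist of a Riemannian metric $\bar g$ and a second fundamental form $\bar k$ on $Y$, and a function $f_0\geq0$ on $T^*Y$, which together solve the constraint equations. We write $(\bar g_0,\bar k_0,0)$ for the data of $g_0$.

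\begin{thm}[Stability with collisionless matter; informal version]\label{ThmInformal}
Suppose that $m=0$, or that $m>0$ and $\Lambda M^2>4/5625$. Consider smooth data close to $(\bar g_0,\bar k_0,0)$, with $f_0$ supported in a fixed compact set. If $m=0$, this set should contain neither the zero momentum nor a null generator of a horizon. Then \eqref{EqEV} has a solution on $\Omega$ with these data, and there are $b$ near $b_0$ and $\alpha>0$ such that
\[
  g-g_b=O(e^{-\alpha t}),\qquad T=O(e^{-\alpha t}).
\]
\end{thm}

No symmetry is assumed. The data may be those of a slowly rotating black hole surrounded by matter, and particles may stay near trapped orbits for all time. The constant $4/5625$ marks the appearance of stable circular orbits \cite{SH}, and it is sharp (Proposition~\ref{PropSharp}).

To our knowledge, this is the first non-linear stability theorem for a black hole coupled to kinetic matter outside of symmetry, for any value of $m$ or $\Lambda$. The closest earlier results are the vacuum theorem of Hintz and Vasy \cite{HV}, and the theorem of Velozo Ruiz \cite{Vel} on spherically symmetric massless perturbations of Schwarzschild spacetime. We do not treat large angular momenta, non-compact momentum support, or matter on bound orbits.

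\subsection{Main ideas of the proof}

In wave map gauge, the linearized Einstein equation on $g_0$ has finitely many non-decaying modes. The key idea of \cite{HV} is to add a constraint damping term, after which each of these modes is a sum of a pure gauge mode and a variation of $b$. All of them can then be cancelled by adjusting a finite-dimensional parameter $\bc=(b-b_0,\theta)$, where $\theta$ is a compactly supported change of the gauge condition. This works for arbitrary sources, including those which violate the constraints. We rely on this feature, since we shall switch off the matter and the non-linear terms at a large time $\tau$.

The difficulty is the trapping. It causes a loss of derivatives in the decay estimates for waves. It also squeezes $f$ into an exponentially thin layer around the set $\Gamma$ of geodesics emanating from trapped orbits, so that each derivative of $f$ grows exponentially. Moreover, the position of the layer depends on the unknown metric, and its displacement may be much larger than its thickness.

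We use two levels of regularity. At the lower level we prove exponential decay. At the level of $N\gg1$ derivatives we only prove a bound $e^{\kappa Nt}$, with no loss of derivatives and with $\kappa>0$ as small as we like. Interpolation then gives decay for a fixed number of derivatives, which is enough to absorb the loss at the trapping.

To obtain the bound $e^{\kappa Nt}$ for $T$, we foliate a neighborhood of $\Gamma$ by graphs and transport the leaves with the geodesic flow of $g$. They remain graphs, and the distance $j$ between neighboring leaves decays exponentially. In velocity averages, $f$ appears multiplied by $j$. The top order derivatives of the metric enter the estimate through the quantity $j\,df$, whose two factors decay and grow at the same rate. Even a polynomial loss at this point would break the argument. We show that $j\,df$ is uniformly bounded.

Finally, for each $\tau$ the parameter $\bc$ must solve a finite-dimensional equation. Our estimates bound its solutions a priori, so Brouwer's degree is independent of $\tau$ and a solution exists. In particular, we never have to invert the linearized Einstein--Vlasov system.

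We now state the result precisely. A geodesic of $g_0$ has a conserved energy $E$ and angular momentum $L\geq0$. In terms of an affine parameter $s$,
\begin{equation}\label{EqRadial}
  \Bigl(\frac{dr}{ds}\Bigr)^2=E^2-W_L(r),\qquad \frac{d^2r}{ds^2}=-\frac12W_L'(r),\qquad W_L=\mu\cdot\Bigl(m^2+\frac{L^2}{r^2}\Bigr).
\end{equation}

\begin{definition}\label{DefAdm}
We call $L$ \emph{hyperbolic} if $W_L$ has exactly one critical point in $(0,\infty)$, and this point is a non-degenerate maximum. A compact set $\cK\subset T^*Y$ is \emph{admissible} if every geodesic of $g_0$ which starts in $\cK$ and never leaves $Y$ has hyperbolic $L$. If $m=0$, we also require $(E,L)\neq(0,0)$ on $\cK$.
\end{definition}

By Lemma~\ref{LemmaAdm}, the compact sets in Theorem~\ref{ThmInformal} are admissible.

\begin{thm}[Stability with collisionless matter; precise version]\label{ThmMain}
Let $0<9\Lambda M^2<1$ and $m\geq0$, and let $\cK$ be admissible. There is $\alpha>0$ such that for every $k\geq5$ there exist $N$, $\delta_0>0$ and $C$ with the following property. Let $(\bar g,\bar k,f_0)$ be smooth data solving the constraint equations, with $\supp f_0\subset\cK$ and
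\[
  \delta:=\|\bar g-\bar g_0\|_{H^{N+1}}+\|\bar k-\bar k_0\|_{H^N}+\|f_0\|_{H^N}\leq\delta_0.
\]
Then \eqref{EqEV} has a smooth solution $(g,f)$ on $\Omega$ with these data, and there is $b$ with $|b-b_0|\leq C\delta$ such that for all $t\geq0$,
\[
  \|(g-g_b)(t)\|_{H^{k+1}}+\|\pa_tg(t)\|_{H^k}+\|T(t)\|_{H^k}+\sup_x\int f(t,x,p)\,dp\leq C\delta e^{-\alpha t/2}.
\]
\end{thm}

\subsection{Further consequences}

For massive particles, Theorem~\ref{ThmMain} also says something below the threshold. For any value of $\Lambda M^2$, it applies whenever the trapped particles have angular momenta outside a certain compact subset of $(0,\infty)$; see Lemma~\ref{LemmaAdm}. Some restriction of this kind is needed.

\begin{prop}\label{PropSharp}
If $m>0$ and $\Lambda M^2<4/5625$, then there is a compact set $\cK$ for which the conclusion of Theorem~\ref{ThmMain} is false.
\end{prop}

\subsection{Previous and related work}

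The vacuum theorem \cite{HV} was extended to the Einstein--Maxwell system by Hintz \cite{HinKN}, and reproved with a bootstrap argument by Fang \cite{Fang}. Hintz, Petersen and Vasy \cite{HPV} treat the full subextremal range, assuming mode stability. For $\Lambda=0$, see \cite{HinKerr} and the references there.

For the Einstein--Vlasov system without symmetry, stability is known for several spacetimes without black holes. These include de~Sitter space \cite{Rin}, Minkowski space \cite{Tay,LT,FJS,BFJST} and the Milne model \cite{AF}. Linear Vlasov fields on fixed black hole backgrounds were studied by Andersson--Blue--Joudioux \cite{ABJ}, Bigorgne \cite{Big}, Weissenbacher \cite{Wei} and Velozo Ruiz \cite{Vel,Vel2}. The use of the unstable manifold of the trapped set to prove decay of the energy-momentum tensor goes back to \cite{Vel,Vel2}. Static shells of matter around a black hole, for small $\Lambda>0$, were constructed in \cite{AFT}.

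Several of our tools come from other contexts. Transporting graphs is the classical way of constructing unstable manifolds \cite{HPS}; see \cite{HinTrap} for asymptotically stationary spacetimes. Interpolating between a crude top order bound and a sharp low order bound is a device used, for instance, by Rodnianski and Speck \cite{RS}. A linear decay estimate serves as a black box next to a separate top order estimate in \cite{Fang,DHRT}. The commutation in \S\ref{SecHRB} is related to those of Holzegel--Kauffman \cite{HK} and Mavrogiannis \cite{Mav}.

\subsection{Outline of the paper}

In \S\ref{SecHyp} we fix the gauge, and in \S\ref{SecGeo} we describe the geodesics of $g_0$. The three ingredients of the proof are stated in \S\ref{SecKey}. One is quoted from \cite{HV}, and the other two are proved in \S\S\ref{SecHRB}--\ref{SecDVA}. They are combined in \S\ref{SecNL}, which can be read directly after \S\ref{SecKey}.

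\subsection{Notation}

Tensors are identified with their components in the coordinates $(t,x)$. We put
\[
  \|h[t]\|_q=\|h(t)\|_{H^{q+1}(Y)}+\|\pa_th(t)\|_{H^q(Y)},\qquad H^{1,\alpha}=e^{-\alpha t}H^1(\Omega).
\]
By \emph{Moser estimates} we mean the bound
\begin{equation}\label{EqMoser}
  \|\pa^iu\,\pa^{q-i}v\|_{L^2}\leq C_q\bigl(\|u\|_{L^\infty}\|v\|_{H^q}+\|u\|_{H^q}\|v\|_{L^\infty}\bigr),\qquad 0\leq i\leq q,
\end{equation}
and its usual consequences for products and compositions. Constants implicit in $\lesssim$ may depend on $N$, but never on $t$, $\tau$ or the size $\delta$ of the data. The constants $A,A'$ do not depend on $N$.

\section{Hyperbolic formulation of the Einstein--Vlasov system}\label{SecHyp}

\subsection{The Vlasov equation}

The function $\mu$ has a single critical point $r_s=(3M/\Lambda)^{1/3}$, which is a non-degenerate maximum, and $r_-<3M<r_s<r_+$. Let $\mu_s=\mu(r_s)$. We use the time function of \cite[Lemma~3.1]{HV}, for which the dual metric of $g_0$ is
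\begin{equation}\label{EqDual}
  -\mu_s^{-1}(\pa_t+\beta\pa_r)^2+\mu_s\pa_r^2+r^{-2}g_{\Sph^2}^{-1},\qquad \beta=\sgn(r-r_s)\sqrt{\mu_s(\mu_s-\mu)}.
\end{equation}
The function $\beta$ is smooth, and $\beta'>0$. The metrics $g_b$ form a smooth family of $t$-independent metrics on $\Omega$ \cite[Proposition~3.5]{HV}. For $g$ close to $g_0$, the level sets of $t$ and the boundary $[0,\infty)\times\pa Y$ are spacelike. Future causal curves cross the latter transversally and outwards, so no boundary conditions are needed.

A future directed momentum of mass $m$ has the form $-H_g\,dt+p\cdot dx$, where $H_g$ is a smooth function of $p\in\R^3$ and $g(t,x)$. (If $m=0$, we exclude $p=0$.) We regard $f$ as a function of $(t,x,p)$. The Vlasov equation and the energy-momentum tensor are then
\begin{equation}\label{EqVlasov}
\begin{gathered}
  (\pa_t+V_g)f=0,\qquad V_g=\pa_pH_g\cdot\pa_x-\pa_xH_g\cdot\pa_p,\\
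  T_{\mu\nu}=\int\frac{p_\mu p_\nu\,f}{p^t\sqrt{|\det g|}}\,dp.
\end{gathered}
\end{equation}
The first equation implies $\nabla^\mu T_{\mu\nu}=0$. The components of $T$ and of $S[g,f]:=T-\frac12(\tr_gT)g$ are \emph{velocity averages}
\[
  \langle\cM\rangle(t,x)=\int\cM\bigl(x,p,g(t,x)\bigr)f(t,x,p)\,dp
\]
with smooth weights $\cM$.

\subsection{The gauge}

We recall the setup of \cite[\S11.2]{HV}, with the sign of the metric reversed. Let $\chi(t)$ be a cutoff with $\chi=0$ for $t\leq1$ and $\chi=1$ for $t\geq2$, and put $g_{b_0,b}=(1-\chi)g_0+\chi g_b$. In terms of Christoffel symbols, let
\[
  \Upsilon(g)_\mu=g_{\mu\kappa}g^{\nu\lambda}\bigl(\Gamma(g)-\Gamma(g_0)\bigr)^\kappa_{\nu\lambda}.
\]
Two objects are constructed in \cite{HV}. The first is a $t$-independent operator $\tdel$, which differs from the symmetric gradient of $g_0$ by a term of order zero. The second is a finite-dimensional space $\Theta$ of smooth $1$-forms supported in $1\leq t\leq2$, denoted $\overline\Theta$ there. For $\bc=(b-b_0,\theta)\in\R^4\times\Theta$ and $g=g_{b_0,b}+h$, put
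\[
  P(\bc,h)=\Ric(g)-\Lambda g-\tdel\bigl(\Upsilon(g)-\Upsilon(g_{b_0,b})-\theta\bigr).
\]
The principal part of $P$ is $-\frac12g^{\mu\nu}\pa_\mu\pa_\nu h$. We will solve
\begin{equation}\label{EqGauged}
  P(\bc,h)=S[g,f],\qquad(\pa_t+V_g)f=0.
\end{equation}

By \cite[Proposition~3.10]{HV}, the pair $(\bar g,\bar k)$ determines Cauchy data $h[0]$ for which $\Upsilon(g)=0$ at $t=0$. They are independent of $\bc$, and $\|h[0]\|_N\lesssim\delta$. A solution of \eqref{EqGauged} with these data solves \eqref{EqEV}. Indeed, the Bianchi identity and $\nabla^\mu T_{\mu\nu}=0$ give a homogeneous wave equation for $\Upsilon(g)-\Upsilon(g_{b_0,b})-\theta$. Its Cauchy data vanish by the choice of $h[0]$ and the constraint equations.

Let $L_b$ be the linearization of $g\mapsto\Ric(g)-\Lambda g-\tdel\Upsilon(g)$ at $g_b$, and let $Z=D_\bc P(0,0)$. The tensor $Z\bc$ is smooth and supported in $1\leq t\leq2$. Define $\cN$ by
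\[
  P(\bc,h)=L_bh+Z\bc+\cN(\bc,h).
\]
Then $\cN$ vanishes to second order at $(\bc,h)=0$. For $t\geq2$ it has $t$-independent coefficients and vanishes to second order at $h=0$, for each $\bc$.

For $\tau\geq1$, let $\chi_\tau(t)=\chi(\tau-t)$. The \emph{truncated system} is
\begin{equation}\label{EqTrunc}
  L_bh+Z\bc+\chi_\tau\cdot\bigl(\cN(\bc,h)-S[g,f]\bigr)=0,\qquad(\pa_t+V_g)f=0.
\end{equation}
It agrees with \eqref{EqGauged} for $t\leq\tau-2$, and its first equation is linear for $t\geq\tau-1$. Like \eqref{EqGauged}, it couples a principally scalar quasilinear wave equation to a transport equation, so the standard local theory applies \cite{CB,Rin}. Smooth solutions exist locally, are unique, and depend continuously on $(\tau,\bc)$. They persist as long as $g$ stays close to $g_0$, the norm $\|h[t]\|_5$ stays bounded, and $\supp f$ stays in a compact set (disjoint from $p=0$ if $m=0$).

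\section{Geodesics of Schwarzschild--de~Sitter black holes}\label{SecGeo}

\subsection{Admissible sets}

Write $p\cdot dx=\xi\,dr+\eta$ with $\eta\in T^*_\omega\Sph^2$, so that $L=|\eta|$. By \eqref{EqDual},
\begin{equation}\label{EqHam}
  E=H_{g_0}=\beta\xi+\pi,\qquad \pi=\sqrt{\mu_s(m^2+\mu_s\xi^2+r^{-2}L^2)},
\end{equation}
and
\begin{equation}\label{EqVel}
  \frac{dt}{ds}=\frac{\pi}{\mu_s},\qquad \frac{dr}{ds}=\frac{\beta E}{\mu_s}+\mu\xi,\qquad \frac{d\xi}{dt}=-\beta'\xi+\frac{\mu_sL^2}{r^3\pi}.
\end{equation}
The last equation and $\beta'>0$ show that $\xi$ stays bounded while a geodesic is in $Y$. Also $\pi\gtrsim m+|E|+L$. Consequently, the geodesics starting in an admissible set stay in a compact subset of $\{\pi>0\}$ until they leave $Y$, and $t$ and $s$ are comparable along them.

\begin{lemma}\label{LemmaAdm}
If $m=0$, then every compact set on which $(E,L)\neq(0,0)$ is admissible. If $m>0$, then the non-hyperbolic values of $L$ form a compact subset of $(0,\infty)$, which is empty if $\Lambda M^2>4/5625$.
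\end{lemma}

Note that for $m=0$, the condition $E=L=0$ holds exactly when $p=0$ or when the momentum is tangent to a null generator of a horizon.

\begin{proof}
We compute
\[
  W_L'=2r^{-4}\Bigl(m^2r^2\bigl(M-\tfrac13\Lambda r^3\bigr)-L^2(r-3M)\Bigr).
\]
If $m=0$, then every $L>0$ is hyperbolic, with critical point $3M$. A geodesic with $L=0$ and $E\neq0$ leaves $Y$ by \eqref{EqRadial}.

Let $m>0$. All critical points lie in $(3M,r_s]$. There, $W_L'=2r^{-4}(r-3M)(m^2\ell(r)-L^2)$, where
\[
  \ell(r)=\frac{r^2(M-\frac13\Lambda r^3)}{r-3M},\qquad
  \ell'(r)=\frac{r\bigl(M(r-6M)-\frac13\Lambda r^3(4r-15M)\bigr)}{(r-3M)^2}.
\]
The function $\ell$ tends to $+\infty$ at $3M$ and vanishes at $r_s$. Thus $L$ is hyperbolic unless $L^2=m^2\ell(r)$ for some $r$ with $\ell'(r)\geq0$.

For $r\leq15M/4$ and for $r=r_s$, the bracket in the formula for $\ell'$ is at most $-3M(r-3M)<0$, because $\frac13\Lambda r^3\leq M$. It is also negative for $15M/4<r\leq6M$. For $r>6M$, it is negative if and only if
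\[
  \frac{\Lambda}{3}>\frac{M(r-6M)}{r^3(4r-15M)}.
\]
The right hand side attains its maximum $4/(16875M^2)$ at $r=15M/2$. The claims follow.
\end{proof}

\subsection{The outgoing set}

Fix an admissible set $\cK$. Let $I$ be the set of values of $L^2$ for geodesics which start in $\cK$ and never leave $Y$; it is compact. Hyperbolicity is an open condition. We may therefore fix a compact neighborhood $I'\subset[0,\infty)$ of $I$ which is a finite union of intervals and consists of squares of hyperbolic values. For $L^2\in I'$, let $r_L\in[3M,r_s]$ be the critical point of $W_L$, and let $E_L=W_L(r_L)^{1/2}>0$. Both are smooth functions of $L^2$. Put
\[
  \cY=\{y=(r,\omega,\eta)\colon r_1\leq r\leq r_2,\ (\omega,\eta)\in T^*\Sph^2,\ |\eta|^2\in I'\}.
\]

\begin{lemma}\label{LemmaOut}
There are smooth functions $\xi^u$ and $a>0$ on $\cY$ such that the following holds in the coordinates $(y,\zeta)$, where $\zeta=a\cdot(\xi-\xi^u)$.
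\begin{enumerate}
\item The $y$-component of $V_{g_0}$ is $V_0(y)+O(\zeta)$ for a vector field $V_0$ on $\cY$. Its $\zeta$-component is $-a\zeta+O(\zeta^2)$. Moreover, $H_{g_0}=E_L+O(\zeta)$ and $dE_L/d(L^2)>0$.
\item The flow $\phi_t$ of $V_0$ is defined on all of $\cY$ for $t\leq0$, and $\|d\phi_t\|\lesssim1+|t|$.
\item For every $\sigma>0$ there is $t_\sigma$ such that a geodesic from $\cK$ which is still in $Y$ at a time $t\geq t_\sigma$ satisfies $|\zeta|<\sigma$ and $\operatorname{dist}(L^2,I)<\sigma$ at that time.
\end{enumerate}
\end{lemma}

We put $\Gamma=\{\zeta=0\}$ and
\begin{equation}\label{EqLambda}
  \lambda=\min_\cY a>0.
\end{equation}
If $I$ is empty, then all geodesics from $\cK$ leave $Y$ by a fixed time, and we take $\lambda=1$.

\begin{proof}
The function $\varrho=\sgn(r-r_L)(E_L^2-W_L)^{1/2}$ is a smooth positive multiple of $r-r_L$. Define
\[
  \xi^u=\frac{\varrho-\beta E_L/\mu_s}{\mu}=\frac{E_L^2/\mu_s-m^2-r^{-2}L^2}{\varrho+\beta E_L/\mu_s}.
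\]
The first expression is smooth away from the horizons. The second is smooth near them, since $\varrho$ and $\beta$ have the same sign there. By \eqref{EqHam}--\eqref{EqVel}, the set $\{\xi=\xi^u\}$ consists of the geodesics with $E=E_L$ and $dr/ds=\varrho$. It is therefore invariant, and on it
\[
  \frac{dr}{dt}=\pa_\xi H_{g_0}=a\cdot(r-r_L)
\]
for a smooth positive function $a$ of $(r,L^2)$. This defines $a$.

It follows that $H_{g_0}-E_L=(r-r_L)\zeta+O(\zeta^2)$. By invariance, $V_{g_0}\zeta=-a'\zeta+O(\zeta^2)$ for some function $a'$ on $\cY$. Since $H_{g_0}-E_L$ is conserved, $(r-r_L)(a-a')=0$, and so $a'=a$. Finally, $d(E_L^2)/d(L^2)=\mu(r_L)/r_L^2>0$. This proves (1).

Along the backward flow of $V_0$, the value of $L^2$ is constant and $r$ converges exponentially to $r_L$. The first derivatives of $r(t)$ with respect to $(r(0),L^2)$ are bounded. The pair $(\omega,\eta)$ moves along the Hamilton flow of $|\eta|^2$ on $T^*\Sph^2$ for the time $\int_0^t\pa H_{g_0}/\pa(L^2)\,dt'$. This time and its first derivatives are $O(1+|t|)$. The differential of the geodesic flow of $\Sph^2$ grows at most linearly for bounded $\eta$, and (2) follows.

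For (3), consider geodesics which start at $z_n\in\cK$ and are in $Y$ at times $t_n\to\infty$, with phase space positions $z_n'$. Pass to a subsequence with $z_n\to z$ and $z_n'\to z'$. The geodesic from $z$ never leaves $Y$, so $L^2\in I$ at $z$, and hence at $z'$. The geodesic through $z'$ stays in a compact subset of $\{\pi>0\}$ for all negative times. Since $r_L$ is the only critical point of $W_L$ and is a maximum, a solution of \eqref{EqRadial} which is bounded in the past tends to $r_L$. Therefore $E^2=E_L^2$ and $dr/ds=\varrho$. As $\pa_t$ is timelike at $r_L$, we have $E>0$. Hence $z'\in\Gamma$.
\end{proof}

\section{Key ingredients of the proof}\label{SecKey}

\subsection{Linear stability after a finite-dimensional modification}

This is the only deep result that we quote.

\begin{thm}[LSM: Linear Stability with Modifications \cite{HV}]\label{ThmLSM}
Let $\alpha>0$ be sufficiently small. For $b$ near $b_0$ and $d=(F,u_0,u_1)\in H^{1,\alpha}\times H^2(Y)\times H^1(Y)$, there is $\bc(b,d)\in\R^4\times\Theta$, continuous in $(b,d)$ and linear in $d$, such that the solution of
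\[
  L_bu+Z\bc(b,d)=F,\qquad(u,\pa_tu)|_{t=0}=(u_0,u_1)
\]
satisfies $|\bc(b,d)|+\|u\|_{H^{1,\alpha}}\leq C\|d\|$, uniformly in $b$.
\end{thm}

This is \cite[Corollary~5.12]{HV} with $s=1$, applied to the family $L_b$ and the fixed modification map $Z$. Its hypotheses on $L_b$ hold by \cite[Theorem~4.4 and \S9]{HV}. Its surjectivity hypothesis on $Z$ is verified in the proof of \cite[Theorem~11.2]{HV}, using \cite[Proposition~10.2]{HV}. The energy estimate on time intervals of length one then also gives
\begin{equation}\label{EqLSM}
  \sup_{t\geq0}e^{\alpha t}\|u[t]\|_0\lesssim\|d\|.
\end{equation}

\subsection{High regularity bounds for the metric}

\begin{thm}[HRB: High Regularity Bound]\label{ThmHRB}
There is $A>0$ such that for every $N\geq5$ there exists $\eps_0>0$ with the following property. Let $h$ be a smooth solution on $[0,\tau]\times Y$ of the first equation in \eqref{EqTrunc}, with a given source $S$. Suppose that $|\bc|+\|h[t]\|_5+\|S(t)\|_{L^\infty}\leq\eps_0$ for $0\leq t\leq\tau$. Then
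\[
  \|h[t]\|_N\lesssim e^{At}\|h[0]\|_N+\int_0^te^{A(t-t')}\bigl(|\bc|+\|S(t')\|_{H^N}\bigr)\,dt'.
\]
\end{thm}

What matters here is that the rate $A$ is the same for all $N$.

\subsection{Estimates for velocity averages}

\begin{thm}[DVA: Decay and regularity of Velocity Averages]\label{ThmDVA}
Let $\cK$ be admissible, let $\lambda$ be as in \eqref{EqLambda}, and let $0<\kappa\leq\lambda/2$. For all sufficiently large $N$ there is $\eps_0>0$ with the following property. Let $g=g_0+\gamma$ be a smooth metric on $[0,\tau]\times Y$ with
\begin{equation}\label{EqDVAHyp}
  \|\gamma(t)\|_{C^2(Y)}\leq\eps_0,\qquad\int_0^\tau\|\pa_t\gamma(t)\|_{L^\infty}\,dt\leq\eps_0,\qquad\|\gamma(t)\|_{H^{N+1}}\leq e^{\kappa Nt}.
\end{equation}
Let $f$ solve the Vlasov equation for $g$, with smooth data satisfying $\supp f_0\subset\cK$ and $\|f_0\|_{H^N}\leq\delta$. Then $\supp f(t)$ stays in a fixed compact subset of $\{\pi>0\}$, and for every smooth weight $\cM$,
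\begin{equation}\label{EqDVA}
  \sup_x\int|f(t,x,p)|\,dp\lesssim\delta e^{-\lambda t/2},\qquad\|\langle\cM\rangle(t)\|_{H^N}\lesssim\delta e^{\kappa Nt}.
\end{equation}
\end{thm}

The rate in the second estimate is exactly the one assumed in \eqref{EqDVAHyp}. The regularity $H^N$ is exactly what Theorem~\ref{ThmHRB} needs in order to return $\gamma\in H^{N+1}$.

\section{High regularity bounds for the metric (HRB)}\label{SecHRB}

We prove Theorem~\ref{ThmHRB}. Put $n=\pa_t+\beta\pa_r$ and
\[
  \Box_0=-\mu_s^{-1}n^2+\mu_s\pa_r^2+r^{-2}\Delta_{\Sph^2},
\]
acting on each component of $h$. Multiply the equation by the scalar function which makes the coefficient of $\pa_t^2h$ equal to $-\mu_s^{-1}$. The result has the form
\begin{equation}\label{EqWave}
  \Box_0h+Q^{\mu\nu}\pa_\mu\pa_\nu h=B^\mu\pa_\mu h+Bh+R.
\end{equation}
Here $B^\mu,B$ are fixed smooth matrices which come from $L_{b_0}$. The $Q^{\mu\nu}$ are scalar functions of $(t,x,\bc,h)$ which vanish at $(\bc,h)=0$, and $Q^{tt}=0$. The hypotheses and the Moser estimates give
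\begin{equation}\label{EqQR}
\begin{gathered}
  |Q|+|\pa Q|\lesssim\eps_0,\qquad\|Q\|_{H^N}\lesssim|\bc|+\|h[t]\|_N,\\
  \|R\|_{H^N}\lesssim\eps_0\|h[t]\|_N+|\bc|+\|S\|_{H^N}.
\end{gathered}
\end{equation}

Let $X^J$ be a product of $|J|$ rotation vector fields, and let $v=v_{i,J}=\pa_r^iX^Jh$ with $i+|J|\leq N$. We order the indices $(i,J)$ lexicographically by $(i+|J|,i)$. Rotations commute with $\Box_0$, and $[\pa_r,n]=\beta'\pa_r$. Therefore
\begin{equation}\label{EqComm}
  \Box_0v+Q^{\mu\nu}\pa_\mu\pa_\nu v=2i\mu_s^{-1}\beta'\,nv+B^\mu\pa_\mu v+Bv+R_1+R_2.
\end{equation}
The term $R_1$ is a combination, with smooth coefficients, of those $v_{i',J'}$ which precede $v_{i,J}$ and of their first derivatives. Indeed, apart from the displayed term, the only commutator of top order is a multiple of $\Delta_{\Sph^2}\pa_r^{i-1}X^Jh$. This is a sum of first derivatives of terms $v_{i-1,J'}$ with $|J'|=|J|+1$. The term $R_2$ collects the derivatives of $R$ and the commutators with $Q$. By \eqref{EqMoser} and \eqref{EqQR},
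\[
  \|R_2\|_{L^2}\lesssim\eps_0\|h[t]\|_N+|\bc|+\|S\|_{H^N}.
\]

Let $\mathcal E_{i,J}\simeq\|v[t]\|_0^2$ be the energy obtained by multiplying \eqref{EqComm} by $-nv$ and adding $\|v\|_{L^2}^2$. The flux through $\pa Y$ has a favorable sign. So does the contribution $-2i\mu_s^{-1}\beta'|nv|^2$ of the first term on the right, because $\beta'>0$. Hence
\[
  \frac{d}{dt}\mathcal E_{i,J}\leq A_0\mathcal E_{i,J}+C\mathcal E_{i,J}^{1/2}\bigl(\|R_1\|_{L^2}+\|R_2\|_{L^2}\bigr),
\]
with $A_0$ independent of $i,J,N$.

Let $\mathcal E$ be a weighted sum of the $\mathcal E_{i,J}$. Choose the positive weights to decrease so quickly along our ordering that the terms $R_1$ contribute at most $\mathcal E$ in total. Then choose $\eps_0$ so small that the terms $\eps_0\|h[t]\|_N$ do so as well. This gives
\[
  \frac{d}{dt}\mathcal E\leq(A_0+2)\mathcal E+C_N\mathcal E^{1/2}\bigl(|\bc|+\|S\|_{H^N}\bigr).
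\]
Since $\mathcal E^{1/2}\simeq\|h[t]\|_N$, the theorem follows with $A=(A_0+2)/2$. \qed

\section{Decay and regularity of velocity averages (DVA)}\label{SecDVA}

We prove Theorem~\ref{ThmDVA}. Put $\nu=\kappa/2\leq\lambda/4$. We will choose, in this order, a large $N$, a small $\sigma>0$, a large time $t_0$, and a small $\eps_0$. We write $\varpi=\sigma+\eps_0$. Constants which multiply $\varpi$ below are independent of $\sigma$ and $t_0$.

\subsection{Transport estimates on the outgoing set}

\begin{lemma}\label{LemmaTransport}
There is a Riemannian metric on $\cY$ for which
\begin{equation}\label{EqAdapted}
  \langle\nabla_vV_0,v\rangle\geq-\nu|v|^2,\qquad v\in T\cY.
\end{equation}
Moreover, let $B_0$ be a smooth matrix-valued function on $\cY$. There are a constant $A'$ and, for each $q\geq1$, a norm $|\cdot|_q$ equivalent to that of $H^q(\cY)$, with the following property. Suppose that $V_0+\tV(t)$ is outward pointing or tangent at $\pa\cY$, and that $(\pa_t+V_0+\tV)u=B_0u+\varphi$. Then
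\begin{equation}\label{EqTransport}
\begin{split}
  \frac{d}{dt}|u|_q&\leq\bigl(A'+q\nu+C_q\|\tV\|_{C^1}\bigr)|u|_q+C_q\|\varphi\|_{H^q}\\
  &\qquad+C_q\min\bigl\{\|\tV\|_{H^q}\|u\|_{C^1},\ \|\tV\|_{H^{q+1}}\|u\|_{L^\infty}\bigr\}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Take any Riemannian metric $e_0$ on $\cY$. By Lemma~\ref{LemmaOut}(2), there is $s_0>0$ with $e^{-2\nu s_0}\phi_{-s_0}^*e_0\leq e_0$. Put $e_1=\int_0^{s_0}e^{-2\nu s}\phi_{-s}^*e_0\,ds$. Integration by parts gives
\[
  -\mathcal L_{V_0}e_1=e^{-2\nu s_0}\phi_{-s_0}^*e_0-e_0+2\nu e_1\leq2\nu e_1,
\]
which is \eqref{EqAdapted} for $e_1$.

Now apply $\nabla^i$, $i\leq q$, to the equation, and pair with $\nabla^iu$ in $L^2$. The transport term produces a boundary term of favorable sign and a divergence term. The top order part of the commutator with $V_0$ is the action of $-\nabla V_0$ on each of the $i$ slots of $\nabla^iu$. By \eqref{EqAdapted}, it contributes at most $i\nu\|\nabla^iu\|_{L^2}^2$.

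The other commutators with $V_0$ and $B_0$ involve fewer than $i$ derivatives of $u$. They add at most $1$ to the growth rate if we take $|u|_q^2=\sum_{i\leq q}c_q^{2i}\|\nabla^iu\|_{L^2}^2$ with $c_q>0$ small. Thus we may set $A'=1+\sup|B_0|+\sup|\operatorname{div}V_0|$.

The commutators with $\tV$ are sums of products $\nabla^l\tV\,\nabla^{i+1-l}u$ with $1\leq l\leq i$, and of terms of lower order. Applying \eqref{EqMoser} to the pair $(\nabla\tV,\nabla u)$ gives the first entry of the minimum. Applying it to the pair $(\nabla\tV,u)$ gives the second.
\end{proof}

\subsection{A foliation transported by the geodesic flow}

Let $t_0=t_{\sigma/2}+1$, in the notation of Lemma~\ref{LemmaOut}(3). For small $\eps_0$, the flows of $V_g$ and $V_{g_0}$ are close on $[0,t_0]$, and both cross $\pa Y$ transversally. Hence
\begin{equation}\label{EqSupp}
  \supp f(t_0)\subset\{|\zeta|<\sigma,\ \operatorname{dist}(L^2,I)<\sigma\}.
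\end{equation}
On $[0,t_0]$, the coefficients of $V_g$ are bounded in $H^N$ on compact subsets of $\{\pi>0\}$. The usual energy estimate for transport equations gives
\begin{equation}\label{EqEarly}
  \|f(t)\|_{H^N}\lesssim\delta,\qquad0\leq t\leq t_0.
\end{equation}
This proves the theorem for $t\leq t_0$, and for all $t$ if $I$ is empty. From now on, $t\geq t_0$.

Fix a cutoff $\psi(L^2)$ which equals $1$ near $I$ and is supported in the relative interior of $I'$. Put
\[
  V=V_{g_0}+\psi\cdot(V_g-V_{g_0}),
\]
and denote its components by $V^y$ and $V^\zeta$. The field $V^y$ points outwards at $r=r_1,r_2$, and it is tangent to the rest of $\pa\cY$.

For each label $z\in[-\sigma,\sigma]$, transport the hypersurface $\{\zeta=z\}$ from the time $t_0$ by the flow of $V$. Its image is a graph $\zeta=w(t,y,z)$ as long as the problem
\begin{equation}\label{EqGraph}
  Dw=V^\zeta(t,y,w),\qquad w|_{t=t_0}=z,\qquad\text{where }D=\pa_t+V^y(t,y,w)\cdot\pa_y,
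\end{equation}
has a smooth solution. By Lemma~\ref{LemmaOut}(1), we can write
\begin{equation}\label{EqSplit}
  V^y(t,y,w)=V_0+\tV,\qquad V^\zeta(t,y,w)=-aw+R.
\end{equation}
Here $\tV$ and $R$ are smooth functions of $(y,w,\gamma,\pa_x\gamma)$, with
\[
  \tV=O(|w|+|\gamma|+|\pa_x\gamma|),\qquad R=O(w^2+|\gamma|+|\pa_x\gamma|).
\]
Below, $\nabla$ acts in $y$ at fixed $(t,z)$, and lengths refer to the metric of Lemma~\ref{LemmaTransport}.

\begin{lemma}\label{LemmaGraph}
If $\varpi$ is small, then $w$ exists on $[t_0,\tau]$, and $|w|+|\nabla w|\leq C\varpi$. The function $j=\pa_zw$ satisfies
\[
  0<j\leq e^{-3\lambda(t-t_0)/4}.
\]
The support of $f(t)$ lies in the union of the graphs, and $\psi=1$ near it.
\end{lemma}

\begin{proof}
By \eqref{EqSplit}, $D|w|\leq-\lambda|w|+C(w^2+\eps_0)$, and so $|w|\leq C\varpi$. Differentiating \eqref{EqGraph} in $y$ and using \eqref{EqAdapted}, we find
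\[
  D|\nabla w|\leq\bigl(\nu-\lambda+C\varpi+C|\nabla w|\bigr)|\nabla w|+C\varpi.
\]
Since $\nu\leq\lambda/4$ and $\nabla w=0$ initially, a continuity argument gives $|\nabla w|\leq C\varpi$. In particular, the graphs never fold, so $w$ exists up to the time $\tau$. We also obtain
\begin{equation}\label{EqVSmall}
  \|\tV\|_{C^1}\leq C\varpi.
\end{equation}
Differentiating \eqref{EqGraph} in $z$ gives
\begin{equation}\label{EqJ}
  Dj=\bigl(\pa_\zeta V^\zeta-\pa_\zeta V^y\cdot\pa_yw\bigr)j=\bigl(-a+O(\varpi)\bigr)j,\qquad j|_{t=t_0}=1.
\end{equation}
This proves the bounds for $j$.

Finally, consider a trajectory of $V$ which starts in the set on the right of \eqref{EqSupp}. It stays on one of the graphs, so $H_g=E_L+O(\varpi)$ along it. As long as $\psi=1$, it is a geodesic of $g$. Then $dH_g/dt=\pa_tH_g$, and by \eqref{EqDVAHyp} the total change of $H_g$ is $O(\eps_0)$. Since $dE_L/d(L^2)>0$, the total change of $L^2$ is $O(\varpi)$. For small $\varpi$, the trajectory therefore stays in the interior of $\{\psi=1\}$.
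\end{proof}

In particular, $\supp f(t)$ stays in a fixed compact subset of $\{\pi>0\}$, and $(\pa_t+V)f=0$. Put $F(t,y,z)=f(t,y,w(t,y,z))$, so that $DF=0$. Define the $\R^7$-valued function
\[
  \bG=(G_0,G_x,G_p)=j\cdot(f,\pa_xf,\pa_pf)\big|_{\zeta=w},
\]
where the derivatives are taken in the Cartesian coordinates $(x,p)$. For fixed $(t,x)$ we can use $(\eta,z)$ as integration variables, with $dp=r^{-2}a^{-1}j\,d\eta\,dz$. Thus
\begin{equation}\label{EqAverages}
\begin{split}
  \langle\cM\rangle&=\iint\cM\,G_0\,\frac{d\eta\,dz}{r^2a},\\
  \pa_x\langle\cM\rangle&=\iint\bigl((\pa_x\cM)G_0+\cM\,G_x\bigr)\frac{d\eta\,dz}{r^2a},
\end{split}
\end{equation}
where $\pa_x\cM$ includes the derivative falling on $g$. Since $|F|\lesssim\delta$, the bound for $j$ proves the first estimate in \eqref{EqDVA}.

The next lemma is the borderline estimate announced in the introduction.

\begin{lemma}\label{LemmaG}
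We have $|\bG|\lesssim\delta$, uniformly in $t$.
\end{lemma}

\begin{proof}
By \eqref{EqEarly}, $|\nabla F|+|\pa_zF|\lesssim\delta$ at the time $t_0$. Differentiate $DF=0$ in $y$. By \eqref{EqAdapted} and \eqref{EqVSmall}, $D|\nabla F|\leq(\nu+C\varpi)|\nabla F|$, and hence
\[
  |\nabla F|\lesssim\delta e^{\lambda(t-t_0)/2}.
\]
Differentiating in $z$ instead, and using Lemma~\ref{LemmaGraph}, we get
\[
  D\pa_zF=-j\,\pa_\zeta V^y\cdot\pa_yF=O\bigl(\delta e^{-\lambda(t-t_0)/4}\bigr).
\]
The right hand side is integrable in time, so $|\pa_zF|\lesssim\delta$. By the chain rule,
\[
  j\,\pa_\zeta f=\pa_zF,\qquad j\,\pa_yf=j\,\pa_yF-(\pa_yw)\,\pa_zF
\]
on the graphs. Both expressions are $O(\delta)$.
\end{proof}

\subsection{Top order estimates}

The Cartesian differential of $f$ satisfies $(\pa_t+V)df=-(dV)^\top df$. Together with \eqref{EqJ}, this gives a linear system
\begin{equation}\label{EqGSystem}
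  D\bG=B\,\bG,
\end{equation}
in which $B$ is a smooth function of $(y,w,\nabla w,\gamma,\pa_x\gamma,\pa_x^2\gamma)$. Let $B_0(y)$ be its value when all arguments except $y$ vanish. This matrix depends only on $g_0$ and $I'$.

Let $A'$ be a constant for which Lemma~\ref{LemmaTransport} holds both with this $B_0$ and with $B_0=-a$. Fix $N\geq5$ so large that
\begin{equation}\label{EqN}
  A'+N\nu+2\leq\kappa N.
\end{equation}
This is possible because $\nu=\kappa/2$.

We first estimate $w$, for fixed $z$. By the Moser estimates and \eqref{EqDVAHyp},
\[
  \|\tV\|_{H^N}\leq C_N\bigl(|w|_N+e^{\kappa Nt}\bigr),\qquad\|R\|_{H^N}\leq C_N\bigl(\varpi|w|_N+e^{\kappa Nt}\bigr).
\]
Apply \eqref{EqTransport} to \eqref{EqGraph} with $q=N$, using the first entry of the minimum and $\|w\|_{C^1}\leq C\varpi$. We obtain
\[
  \frac{d}{dt}|w|_N\leq(A'+N\nu+C_N\varpi)|w|_N+C_Ne^{\kappa Nt}.
\]
Choose $\varpi$ so small that $C_N\varpi\leq1$. Then \eqref{EqN} gives
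\begin{equation}\label{EqWTop}
  \|w\|_{H^N}+\|\tV\|_{H^N}\lesssim e^{\kappa Nt}.
\end{equation}

Next we estimate $\bG$. We have $|B-B_0|\leq C\varpi$. Also $\|B-B_0\|_{H^{N-1}}\lesssim e^{\kappa Nt}$, by \eqref{EqWTop} and \eqref{EqDVAHyp}. Apply \eqref{EqTransport} to \eqref{EqGSystem} with $q=N-1$ and $\varphi=(B-B_0)\bG$, now using the second entry of the minimum:
\[
  \frac{d}{dt}|\bG|_{N-1}\leq(A'+N\nu+C_N\varpi)|\bG|_{N-1}+Ce^{\kappa Nt}\|\bG\|_{L^\infty}.
\]
By Lemma~\ref{LemmaG} and \eqref{EqN}, and after shrinking $\varpi$ once more,
\[
  |\bG(t,\cdot,z)|_{N-1}\lesssim\bigl(|\bG(t_0,\cdot,z)|_{N-1}+\delta\bigr)e^{\kappa Nt}.
\]
The integral over $z$ of the initial norm is $O(\delta)$, by \eqref{EqEarly}.

It remains to insert these bounds into \eqref{EqAverages}. The coefficients of $\bG$ there are smooth functions of $(y,w,\gamma,\pa_x\gamma)$. Thus the integrands have $H^{N-1}(\cY)$ norm $\lesssim|\bG|_{N-1}+\delta e^{\kappa Nt}$. Integration in $\eta$ commutes with $\pa_r$ and with rotations, so it maps $H^{N-1}(\cY)$ boundedly to $H^{N-1}(Y)$. Therefore $\langle\cM\rangle$ and $\pa_x\langle\cM\rangle$ are $O(\delta e^{\kappa Nt})$ in $H^{N-1}(Y)$. This is the second estimate in \eqref{EqDVA}. \qed

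\section{Non-linear stability}\label{SecNL}

\subsection{The a priori estimate}

Fix $\alpha\in(0,\lambda/8]$ for which Theorem~\ref{ThmLSM} holds. Given $k\geq5$, put $\kappa=\alpha/(8k)$. Fix $N\geq8k$ so large that Theorem~\ref{ThmDVA} applies and $\kappa N\geq A+1$. We may assume that $\delta>0$. Let $\eps=C_*\delta$, where the large constant $C_*$ is chosen below.

Suppose that the solution $(h,f)$ of \eqref{EqTrunc} with our initial data exists on $[0,\tau]$. We then define
\begin{align*}
  \mathcal B(\tau,\bc)&=\sup_{0\leq t\leq\tau}\bigl(e^{\alpha t}\|h[t]\|_0+e^{-\kappa Nt}\|h[t]\|_N\bigr),\\
  d(\tau,\bc)&=\bigl(\chi_\tau\cdot(S[g,f]-\cN(\bc,h)),\ h[0]\bigr),\\
  \Phi(\tau,\bc)&=\bc-\bc\bigl(b,d(\tau,\bc)\bigr),
\end{align*}
where $b$ is determined by $\bc=(b-b_0,\theta)$, and the last line uses the map of Theorem~\ref{ThmLSM}. Thus $\Phi=0$ says that $\bc$ is the modification which Theorem~\ref{ThmLSM} prescribes for the source generated by $\bc$ itself.

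\begin{lemma}\label{LemmaApriori}
Let $C_*$ be large, and then let $\delta$ be small. If $|\bc|\leq\eps$, $\mathcal B(\tau,\bc)\leq\eps$ and $\Phi(\tau,\bc)=0$, then $|\bc|+\mathcal B(\tau,\bc)\leq\eps/2$.
\end{lemma}

\begin{proof}
By interpolation, for $0\leq t\leq\tau$,
\begin{equation}\label{EqInterp}
  \|h[t]\|_k\lesssim\eps\,e^{(-\alpha(1-k/N)+\kappa k)t}\leq\eps\,e^{-3\alpha t/4}.
\end{equation}
For small $\eps$, the tensor $\gamma=g_{b_0,b}-g_0+h$ therefore satisfies \eqref{EqDVAHyp}. Interpolating between the two bounds in \eqref{EqDVA} gives
\begin{equation}\label{EqAvDecay}
  \|\langle\cM\rangle(t)\|_{H^k}\lesssim\delta\,e^{(-\frac\lambda2(1-k/N)+\kappa k)t}\leq\delta e^{-2\alpha t}
\end{equation}
for every smooth weight. The Vlasov equation implies
\[
  \pa_t\langle\cM\rangle=-\pa_x\cdot\langle\cM\,\pa_pH_g\rangle+\int\bigl((\pa_t+V_g)\cM\bigr)f\,dp.
\]
Hence also $\|\pa_t\langle\cM\rangle\|_{L^2}\lesssim\delta e^{-2\alpha t}$, and so $\|\chi_\tau S\|_{H^{1,\alpha}}\lesssim\delta$.

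Solve \eqref{EqTrunc} for $\pa_t^2h$, and differentiate the result once in $t$. The bounds above give
\[
  \|\pa_t^2h\|_{H^2}+\|\pa_t^3h\|_{L^2}\lesssim\eps e^{-3\alpha t/4}.
\]
By the vanishing properties of $\cN$, this tensor and its first derivatives are $O(\eps^2e^{-3\alpha t/2})$ in $L^2(Y)$. Altogether, $\|d(\tau,\bc)\|\lesssim\delta+\eps^2$.

Since $\Phi=0$, uniqueness for the linear wave equation shows that $h$ coincides on $[0,\tau]$ with the solution $u$ of Theorem~\ref{ThmLSM}. By \eqref{EqLSM},
\[
  |\bc|+\sup_{t\leq\tau}e^{\alpha t}\|h[t]\|_0\lesssim\delta+\eps^2.
\]
Theorem~\ref{ThmHRB}, the bound $\|S(t)\|_{H^N}\lesssim\delta e^{\kappa Nt}$ and the inequality $\kappa N\geq A+1$ now yield
\[
  \|h[t]\|_N\lesssim(\delta+|\bc|)e^{\kappa Nt}.
\]
Thus $|\bc|+\mathcal B\leq C_1(\delta+\eps^2)$, with $C_1$ independent of $\tau$ and $C_*$. Take $C_*\geq4C_1$, and then take $\delta$ so small that $C_1\eps\leq1/4$.
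\end{proof}

\subsection{Proof of non-linear stability}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Fix $\tau_1>1$. Let $\cO$ be the set of all $(\tau,\bc)\in[1,\tau_1]\times(\R^4\times\Theta)$ such that $|\bc|<\eps$, the solution of \eqref{EqTrunc} exists on $[0,\tau]$, and $\mathcal B(\tau,\bc)<\eps$. By the local theory, $\cO$ is relatively open.

Consider a point $(\tau,\bc)$ of the closure of $\cO$. By continuous dependence, its solution obeys the bounds expressed by $\mathcal B\leq\eps$ for as long as it exists in $[0,\tau]$. The estimate \eqref{EqInterp} and the support statement of Theorem~\ref{ThmDVA} do not use $\Phi=0$, so the solution persists up to the time $\tau$. Hence $\Phi$ is defined and continuous on the closure of $\cO$. On the relative boundary we have $|\bc|=\eps$ or $\mathcal B=\eps$. By Lemma~\ref{LemmaApriori}, $\Phi$ has no zeros there.

By the general homotopy invariance of Brouwer's degree \cite{LS}, the degree of $\Phi(\tau,\cdot)$ at $0$ on the slice $\cO_\tau=\{\bc\colon(\tau,\bc)\in\cO\}$ is therefore independent of $\tau$. We compute it at $\tau=1$. There $\chi_1=0$ on $\Omega$, and $Z\bc=0$ for $t\leq1$. So $\mathcal B(1,\bc)\lesssim\delta$ and $|\Phi(1,\bc)-\bc|\lesssim\delta$ whenever $|\bc|\leq\eps$. If $C_*$ is large, then $\cO_1$ is the whole ball $\{|\bc|<\eps\}$, and the degree equals $1$.

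Thus for every $\tau$ there is $\bc_\tau$ with $\Phi(\tau,\bc_\tau)=0$ and $|\bc_\tau|+\mathcal B(\tau,\bc_\tau)\leq\eps/2$. Let $\bc=(b-b_0,\theta)$ be the limit of $\bc_\tau$ along a sequence $\tau\to\infty$. The systems \eqref{EqTrunc} and \eqref{EqGauged} agree for $t\leq\tau-2$. By the same continuous dependence argument as above, the solution of \eqref{EqGauged} with parameter $\bc$ exists on all of $\Omega$, and
\[
  e^{\alpha t}\|h[t]\|_0+e^{-\kappa Nt}\|h[t]\|_N\leq C_*\delta,\qquad t\geq0.
\]

By \S\ref{SecHyp}, this is a solution of \eqref{EqEV}; only here do we use the constraint equations. The tensor $g_{b_0,b}-g_b$ is $O(\delta)$ and vanishes for $t\geq2$. The asserted estimates therefore follow from \eqref{EqInterp}, \eqref{EqAvDecay} and \eqref{EqDVA}.
\end{proof}

\subsection{Construction of initial data}

We check that the matter distribution can be prescribed freely.

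\begin{lemma}\label{LemmaData}
Let $N\geq5$, and let $\cK\subset\{\pi>0\}$ be compact. Suppose $f_0$ is smooth, supported in $\cK$, and small in $H^N$. Then there is a smooth solution $(\bar g,\bar k,f_0)$ of the constraint equations with $\delta\lesssim\|f_0\|_{H^N}$.
\end{lemma}

\begin{proof}
Extend $\bar g_0,\bar k_0$ and $f_0$ to a slightly larger shell $Y'$. For a function $u$ and a vector field $X$, put $\bar g=(1+u)\bar g_0$, and define $\bar k$ by
\[
  \bar k-(\tr_{\bar g}\bar k)\bar g=\bar k_0-(\tr_{\bar g_0}\bar k_0)\bar g_0+\mathcal L_X\bar g_0-(\operatorname{div}X)\bar g_0.
\]
The constraints become a second order system for $(u,X)$. Up to non-zero constant factors, its linearization at $(u,X,f_0)=0$ has the Laplacian as its principal part.

This linearization has a bounded right inverse $H^N(Y')\to H^{N+2}(Y')$. Indeed, extend it to an operator of the same type on a closed connected manifold. By unique continuation for the adjoint, the range of the extension has a complement consisting of smooth sections supported outside $Y'$; this is the argument of \cite[\S11.3]{HV}. The implicit function theorem now gives a solution on $Y'$. It is smooth on $Y$ by elliptic regularity.
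\end{proof}

\subsection{Bound orbits}

\begin{proof}[Proof of Proposition~\ref{PropSharp}]
By the proof of Lemma~\ref{LemmaAdm}, the radius $r_0=15M/2$ lies in $(3M,r_s)$ and satisfies $\ell'(r_0)>0$. For $L_0^2=m^2\ell(r_0)$, the potential $W_{L_0}$ thus has a strict local minimum at $r_0$. Let $E_0=W_{L_0}(r_0)^{1/2}$. Choose $\rho>0$ small, so that $W_{L_0}(r_0\pm\rho)>E_0^2$. By \eqref{EqRadial}, no momentum with $(H_{g_0},L)$ close to $(E_0,L_0)$ exists over $r=r_0\pm\rho$. Such momenta form a bounded set over $|r-r_0|\leq\rho$.

Let $\cK$ be a small compact neighborhood of a point on the corresponding circular orbit. By Lemma~\ref{LemmaData}, there are arbitrarily small data with $0\neq f_0\geq0$ supported in $\cK$. Suppose that the conclusion of Theorem~\ref{ThmMain} held for them. Then $|b-b_0|+\int_0^\infty\|g-g_b\|_{C^1}\,dt\lesssim\delta$.

The energy $H_{g_b}$ and the Carter constant of $g_b$ \cite{Car} are conserved by $V_{g_b}$. On bounded sets they differ from $H_{g_0}$ and $L^2$ by $O(\delta)$. Hence $H_{g_0}$ and $L^2$ change by only $O(\delta)$ along a geodesic of $g$ starting in $\cK$, as long as $|r-r_0|\leq\rho$. For small $\delta$, such a geodesic can never reach $r=r_0\pm\rho$. So no particle leaves $Y$, and $\iint f\,dp\,dx$ is a positive constant. This contradicts the decay of $\int f\,dp$.
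\end{proof}

\end{document}
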